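# Summability of Prandtl's boundary layer expansion for the Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u^\nu$ solve the no-slip problem
$$u_t+u\cdot\nabla u+\nabla P=\nu\Delta u,\qquad \nabla\cdot u=0,\qquad u|_{y=0}=0$$
in $\mathbb T^{d-1}\times\mathbb R^+$, $d\ge2$, with analytic initial velocity. We prove that, on a time interval independent of $\nu$, the boundary layer expansion in powers of $\varepsilon=\sqrt\nu$ can be summed, and that its sum is exactly $u^\nu$. The summation consists of a Borel transform in $\varepsilon$, one Écalle acceleration, and a Laplace transform in $1/\nu$.

The $m$-th coefficient is bounded by $C^{m+1}m!$, and optimal truncation leaves an error $O(e^{-c/\sqrt\nu})$, uniformly up to the wall. Explicit examples show that this factorial rate is attained, and that ordinary Borel summation can fail both in $\nu$ and in $\sqrt\nu$.

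## 1. Introduction

This paper concerns viscous flow along a flat wall,
$$u_t+u\cdot\nabla u+\nabla P=\nu\Delta u,\quad \nabla\cdot u=0,\quad u|_{y=0}=0,\quad u|_{t=0}=a, \tag{1.1}$$
where $x\in\mathbb T^{d-1}=(\mathbb R/\ell\mathbb Z)^{d-1}$, $y>0$, and the pressure $P$ is periodic in $x$. Put $\varepsilon=\sqrt\nu$ and $Y=y/\varepsilon$. Prandtl's theory [18], carried to higher orders [23], represents the solution by the series
$$u^\nu\sim\sum_{j\ge0}\varepsilon^j\,[U_j(t,x,y)+W_j(t,x,Y)]. \tag{1.2}$$
Here $U_0$ solves the Euler equations, $W_0$ is Prandtl's corrector, and the later profiles solve linear problems that do not contain $\nu$. Re-expansion at fixed $Y$ gives the inner series
$$u^\nu(t,x,\varepsilon Y)\sim\sum_{m\ge0}c_m\varepsilon^m,\qquad c_m=W_m(t,x,Y)+\sum_{j+l=m}\frac{Y^l}{l!}\,\partial_y^lU_j(t,x,0). \tag{1.3}$$

The first terms of (1.2) were justified, for analytic data and short times, by Sammartino and Caflisch [19]. Later work covers vorticity supported away from the wall [13], [6], data analytic only near the wall [11], data that violate the no-slip condition [1], and Gevrey perturbations of concave layers [8]. The inviscid limit can also be proved without correctors [15]. In Sobolev spaces the expansion can be unstable [9].

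These results involve finitely many terms, with an error of the size of a power of $\nu$. They leave open what the whole series says about the flow at a given Reynolds number. How fast do its coefficients grow, and do they determine $u^\nu$? To our knowledge neither question has been answered.

Answers exist for related problems. Exponentially accurate layer expansions are known for ordinary differential equations [7] and linear reaction–diffusion equations [14]. Two-level summability in a parameter is known for some model PDEs [12]. For Navier–Stokes flow without boundaries, Costin and Tanveer [4] proved Borel summability of the small-time series at fixed viscosity.

We answer both questions for analytic data and short times. The solution is recovered from (1.3) by the formulas
$$\varphi(p)=\sum_{m\ge0}c_m\frac{p^m}{m!},\qquad \Phi(q)=\frac1{\sqrt{\pi q}}\int_0^\infty e^{-p^2/4q}\varphi(p)\,dp, \tag{1.4}$$
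$$u^\nu(t,x,\sqrt\nu\,Y)=\frac1\nu\int_0^\infty e^{-q/\nu}\,\Phi(q)\,dq. \tag{1.5}$$
Each function in (1.4) is first defined near $0$ and then continued analytically along $\mathbb R^+$. The passage from $\varphi$ to $\Phi$ is Écalle's acceleration from level 1 to level 2, see [5], [2].

**Note 1.1.** The two levels have a heuristic explanation. Diffusion across a distance of order one has an effect of size $e^{-c/\varepsilon^2}$. Tangential modes whose wavelength equals the layer thickness have the much larger size $e^{-c/\varepsilon}$, and the pressure couples them to the layer.

The proof requires complex viscosities, including some with $\operatorname{Re}\nu<0$, for which (1.1) is ill posed. The main device is the identity
$$\partial_y^2=\partial_z^2+D^2,\qquad z=\sinh y,\qquad D=z\partial_z=\tanh y\,\partial_y. \tag{1.6}$$
A half-strip in $y$ becomes a half-plane in $z$. There we can rotate the contour until $\nu\partial_z^2$ is dissipative. The remaining viscous terms are tangent to the wall, and they can be treated as a perturbation during the first $1/|\nu|$ steps of a Picard expansion.

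**Notation.** Vectors are written $u=(u_\parallel,u_d)$, and $f_k$ is a Fourier coefficient in $x$. We put $\kappa=|k|$ and $\hat k=k/\kappa$, with $\hat k=0$ if $k=0$. Nonzero modes have $\kappa\ge\kappa_0=2\pi/\ell$. The positive constants $C,c$ may change from line to line and never depend on $\nu$.

## 2. Main results

**Assumptions.** The field $a$ is independent of $\nu$ and divergence free, and $a_d=0$ at $y=0$. For some $b,M>0$ it is holomorphic in $\{|\operatorname{Im}x|<b,\ \operatorname{dist}(y,\mathbb R^+)<b\}$, where
$$|a-a_\infty|\le M/(1+|y|)$$
for a constant vector $a_\infty$ with $|a_\infty|\le M$.

No smallness or compatibility condition is imposed, so impulsive starts are included. We write $u^\nu$ for the bounded mild solution of (1.1), which is unique [21]. The positive numbers $T,\nu_0,y_0$ below depend only on $b,M,\ell,d$.

**Theorem 2.1.** *For $0<\nu<\nu_0$ the solution $u^\nu$ exists on $(0,T]$. There are profiles independent of $\nu$, with $|U_j|+e^{cY}|W_j|\le C^{j+1}j!$, such that for all $J\ge0$*
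$$\sup_{t\le T,\ x,\ y}\Big|u^\nu-\sum_{j<J}\varepsilon^j\,[U_j(t,x,y)+W_j(t,x,y/\varepsilon)]\Big|\le C^{J+1}J!\,\varepsilon^J.$$
*In particular, truncation at $J=\lfloor1/(eC\varepsilon)\rfloor$ gives an error $O(e^{-c/\sqrt\nu})$.*

This is proved in §6. An expansion of the form (1.2) with decaying $W_j$ is unique, so these profiles are those of the classical theory.

**Theorem 2.2.** *Fix $t\in(0,T]$, $x$ and $Y>0$.*

*(i) The series $\varphi$ converges near $0$ and continues analytically to a sector around $\mathbb R^+$, where $|\varphi(p)|\le Ce^{C|p|^2}$.*

*(ii) The function $\Phi$, thus defined for small $q>0$, continues analytically along $\mathbb R^+$.*

*(iii) If $0<\nu<\nu_0$ and $\sqrt\nu\,Y<y_0$, then (1.5) holds, and the integral converges absolutely.*

This is proved in §7. Thus, for each fixed $\nu<\nu_0$, the boundary layer coefficients give the exact velocity throughout $0<y<y_0$, a region that does not shrink with $\nu$.

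**Theorem 2.3.** *Fix $t\in(0,T]$ and $Y>0$.*

*(i) For $\lambda,\mu\in(-1,1)$ let*
$$a=\lambda e_1+\mu\sum_{\kappa\in\kappa_0\mathbb N}e^{-\kappa(3+y)}\big[(1-\kappa y)\cos(\kappa x_1)\,e_1+\kappa y\sin(\kappa x_1)\,e_d\big].$$
*Then $\limsup_m(|c_m|/m!)^{1/m}>0$ for almost every $(\lambda,\mu,x_1)$.*

*(ii) For $a=e_1/(1+(y-2)^2)$, the function $\varphi$ is not exponentially bounded on $\mathbb R^+$.*

This is proved in §8.

**Remark 2.4.** Borel summation in $\nu$ would require $|c_m|\le C^{m+1}\Gamma(1+m/2)$, which (i) excludes. Borel summation in $\varepsilon$ is excluded by (ii). Neither level can therefore be omitted in Theorem 2.2.

## 3. The integral equation and its properties

Problem (1.1) is unchanged when $x,y,t,\nu$ are multiplied by a common factor. In §§3–7 we may therefore assume that $b$ exceeds a large absolute constant, and we take $|\nu|\le1$ and $t\le1$.

We eliminate the pressure by a form of Ukai's formula [22]. On each Fourier mode define
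$$Kf=\kappa\int_0^ye^{-\kappa(y-y')}f(y')\,dy',\qquad Lf=\kappa\int_y^\infty e^{-\kappa(y'-y)}f(y')\,dy',$$
with $K=L=0$ for $k=0$. For $f$ with values in $\mathbb C^d$ and $Z$ with values in $\mathbb C^{d-1}$, put
$$\mathcal Qf=f_\parallel+i\hat k\,L(i\hat k\cdot f_\parallel+f_d),\qquad \mathcal RZ=\big(Z-\hat k\,K(\hat k\cdot Z),\ -iK(\hat k\cdot Z)\big).$$

The identities $(\partial_y+\kappa)K=\kappa$ and $(\kappa-\partial_y)L=L(\kappa-\partial_y)=\kappa$ have the following consequences.

- The field $\mathcal RZ$ is divergence free.
- If $u$ is divergence free, then $\mathcal Qu=u_\parallel+i\hat ku_d$. Hence $\mathcal Q\mathcal RZ=Z$ and $\mathcal R\mathcal Qa=a$.
- $\mathcal Qf=0$ exactly when $f$ is a gradient. For $k\ne0$ the potential is $-\kappa^{-1}L(i\hat k\cdot f_\parallel+f_d)$.

So $u=\mathcal RZ$ solves (1.1) if and only if
$$Z_t=\nu\Delta Z+B(Z,Z),\quad Z|_{y=0}=0,\quad Z|_{t=0}=\mathcal Qa,\qquad B(f,g)=-\mathcal Q[\mathcal Rf\cdot\nabla\mathcal Rg]. \tag{3.1}$$

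Let $g_s(y)=(4\pi s)^{-1/2}e^{-y^2/4s}$, where $s=\nu t$ and $s^{1/2}=\varepsilon\sqrt t$. Put
$$H(s)f=\int_0^\infty[g_s(y-y')-g_s(y+y')]f(y')\,dy',\qquad S(t)=e^{-\nu t\kappa^2}H(\nu t).$$
The mild form of (1.1), written mode by mode, is
$$Z=S(t)\mathcal Qa+\mathcal N(Z,Z),\qquad \mathcal N(f,g)=\int_0^tS(t-t')B(f,g)(t')\,dt'. \tag{3.2}$$

**Definition 3.1.** A *scale* is a family of function spaces with norms $\|\cdot\|_r$ increasing in $r\in[0,1]$. An operator $A$ has *order $j$* if $\|Af\|_r\le Ch^{-j}\|f\|_{r+h}$. The scale is *admissible* for a family $S(t)$ if
$$\|S(t)f\|_r\le C\|f\|_r,\qquad \|B(f,g)\|_r\le\frac C{hh'}\|f\|_{r+h}\|g\|_{r+h'}. \tag{3.3}$$

**Remark 3.2.** We have $u\cdot\nabla=u_\parallel\cdot\nabla_x+(u_d\coth y)D$. Hence the bound on $B$ holds in any scale of algebras in which $K,L,\hat k$ have order 0 and $\nabla_x$, $D$, $(\coth y)K$ have order 1.

We use the next lemma in three different scales. It is of Cauchy–Kowalevski type (cf. [16]) and is proved in the Appendix. In it, $S(t)$ is any family satisfying (3.3), and $\mathcal N$ is formed with that family.

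**Lemma 3.3.** *In an admissible scale, let $\sup_t\|Z_0(t)\|_1\le M_0$, let $\Lambda$ have order 2, and define*
$$Z_{n+1}=\nu\int_0^tS(t-t')\Lambda Z_n(t')\,dt'+\sum_{i+j=n}\mathcal N(Z_i,Z_j).$$
*There are $T$ and $C$, depending only on $M_0$ and the constants in the hypotheses, such that the following holds on $(0,T]$.*

*(i) $\|Z_n(t)\|_{1/2}\le C4^{-n}$ for $n|\nu|\le1$. If $\Lambda=0$, this is true for all $n$.*

*(ii) If $\Lambda=0$, then $Z=\sum Z_n$ solves $Z=Z_0+\mathcal N(Z,Z)$. Moreover, every $V$ with $\sup_t\|V\|_1\le M_0$ satisfies*
$$\sup_t\|V-Z\|_0\le2\sup_t\|V-Z_0-\mathcal N(V,V)\|_1.$$

## 4. Solution of (3.2) for $\operatorname{Re}\nu>0$

Let $\psi=\arg\varepsilon$, $|\psi|<\pi/4$, and $\beta_r=(1+r)\pi/32$. Denote by $\Gamma_\vartheta$ the curve $\arg\sinh y=\vartheta$, that is,
$$\operatorname{Im}y=\arctan(\tan\vartheta\,\tanh\operatorname{Re}y),\qquad\operatorname{Re}y>0.$$
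Let $\mathcal D_r$ be the union of the $\Gamma_\vartheta$ with $|\vartheta-\psi|<\beta_r$. The space $\mathcal A_r$ consists of functions holomorphic in $y\in\mathcal D_r$, with norm
$$\|f\|_r=\sum_ke^{(1+r)\kappa}|f_k|_r,\qquad |f|_r=\sup_{\mathcal D_r}|f|+\sup_\vartheta\|Df\|_{L^2(\Gamma_\vartheta)}.$$
The $L^2$ term is needed because the equation becomes dispersive far from the wall as $\operatorname{Re}\nu\to0$.

In $K,L,H$ we integrate along the curve $\Gamma_\vartheta$ through $y$. By Cauchy's theorem, these operators preserve joint holomorphy in $(y,\varepsilon)$. All constants below are uniform in $\psi$ and $\vartheta$.

**Lemma 4.1.** *Let $\Gamma=\Gamma_\vartheta\cup(-\Gamma_\vartheta)$ and $g_s*F=\int_\Gamma g_s(\cdot-y')F(y')\,dy'$.*

*(i) If $y,y'\in\Gamma$ and $\min(|\operatorname{Re}y|,|\operatorname{Re}y'|)\le1$, then*
$$|g_s(y-y')|+|y-y'|\,|\partial g_s(y-y')|\le C|s|^{-1/2}e^{-c|y-y'|/|s|^{1/2}}.$$

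*(ii) $\|g_s*F\|_{L^2(\Gamma)}\le C\|F\|_{L^2(\Gamma)}$.*

*(iii) For bounded $F$, $\ \sup_\Gamma|g_s*F-F|\le C\|\partial_yF\|_{L^2(\Gamma)}$.*

*Proof.* Every chord of $\Gamma$ has a direction $\alpha$ between $0$ and $\vartheta$. Thus $|\alpha-\psi|\le\max(|\psi|,\pi/16)<\pi/4$, and
$$|g_s(y-y')|=|4\pi s|^{-1/2}\exp\big(-|y-y'|^2\cos(2\alpha-2\psi)/4|s|\big).$$

(i) If $|\psi|\le\pi/8$, the cosine is bounded below. Otherwise $|\vartheta|>\pi/16$, and the slope of $\Gamma$ is bounded away from zero on $|\operatorname{Re}y|\le2$. For the chords in question, $|\alpha|$ and hence the cosine are then at least $c/(1+|y-y'|)$. Since $|s|\le1$, (i) follows in both cases.

(ii) Take $F$ smooth and compactly supported, and put $v=g_{\nu t}*F$. Parametrize $\Gamma$ by $\sinh y=e^{i\vartheta}\xi$, $\xi\in\mathbb R$. By (1.6),
$$v_t=\nu e^{-2i\vartheta}v_{\xi\xi}+\nu(\xi\partial_\xi)^2v.$$
For fixed $\nu$ the kernel has Gaussian decay, so $v$ decays rapidly and $v\to F$ as $t\to0$. Arc length is comparable to $\omega\,d\xi$, where $\omega=(1+\xi^2)^{-1/2}$. We have $|\omega_\xi|\le\omega$ and $|\xi(\xi\omega)_\xi|\le\omega$. Integration by parts gives
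$$\frac12\frac d{dt}\int|v|^2\omega\le-|\nu|\cos\frac\pi8\int|v_\xi|^2\omega-\operatorname{Re}\nu\int|\xi v_\xi|^2\omega+2|\nu|\int|v_\xi||v|\,\omega\le C\int|v|^2\omega.$$

(iii) After integration by parts on both sides of $y$, the difference $g_s*F(y)-F(y)$ is the integral of $\partial F(y')$ against $\pm\frac12\operatorname{erfc}w$, where $w=\pm(y'-y)/2s^{1/2}$. Here $|\arg w|\le\pi/4$, so $|\operatorname{erfc}w|\le C/(1+|w|)$. Now apply the Cauchy–Schwarz inequality. ∎

**Lemma 4.2.** *The scale $\mathcal A_r$ is admissible for $S(t)$.*

*Proof.* Let $A$ be $K$, $L$ or $H(s)$, with kernel $\tau(y,y')$ on $\Gamma_\vartheta$. If $y\ne y'$ and $\min(\operatorname{Re}y,\operatorname{Re}y')\le1$, then
$$|\tau|+|y-y'|\,|\partial_y\tau|\le C\sigma e^{-c\sigma|y-y'|},\qquad\sigma=\kappa\ \text{ or }\ |s|^{-1/2}. \tag{4.1}$$
For $H$ this follows from Lemma 4.1(i) and $|y+y'|\ge|y-y'|$. For $K$ and $L$ it holds for all $y\neq y'$, so these two operators are bounded on $L^\infty$ and $L^2$.

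Put $\chi=\min(1,\operatorname{Re}y)$, which is comparable to $|\tanh y|$. The function $F=\chi f$ vanishes at $0$, and $\|\partial_yF\|_2\le C|f|_r$. Extend $F$ to $\Gamma$ as an odd function. Applying Lemma 4.1(iii) to $F$ and (4.1) to $(1-\chi)f$, we get $\sup|Hf|\le C|f|_r$. Next,
$$\chi\,\partial_yAf=\partial_yAF+\int(\chi(y)-\chi(y'))\,\partial_y\tau(y,y')f(y')\,dy'.$$
The first term is $K\partial_yF$, $L\partial_yF$ or $g_s*\partial_yF$, and so is bounded in $L^2$ by $C|f|_r$. By (4.1), the second is at most $Ce^{-c(\operatorname{Re}y-1)_+}\sup|f|$. Thus $A$ has order 0. So does $S(t)$, since $|e^{-\nu t\kappa^2}|\le1$.

It remains to check the other conditions of Remark 3.2. The spaces are algebras, and $\nabla_x$ has order 1. For $|w|=h/20$, the dilation $z\mapsto e^wz$ is bounded from $|\cdot|_{r+h}$ to $|\cdot|_r$. Cauchy's formula in $w$ then shows that $D$ has order 1. Finally,
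$$D(\coth y\,Kf)=\partial_yKf-\frac{Kf}{\sinh y\cosh y},\qquad |\partial_yKf|+\frac{|Kf|}{|y|}\le C\kappa\sup|f|.$$
Use the last bound for $\operatorname{Re}y\le1$, and the boundedness of $K$ elsewhere. This gives $|\coth y\,Kf|_r\le C(1+\kappa)|f|_r$. ∎

The Assumptions and Cauchy's estimates give $\mathcal Qa\in\mathcal A_1$. Lemma 3.3 with $\Lambda=0$ now provides a solution $Z$ of (3.2) on a fixed interval $(0,T]$. It is uniformly bounded and holomorphic in $\varepsilon$ for $|\psi|<\pi/4$. For $\varepsilon>0$ and $y>0$ we have $\mathcal RZ=u^\nu$.

## 5. Approximate solutions in a wider sector

In this section $|\psi|<100^\circ$, and we work in the variable $z=\sinh y$. Let
$$\Omega_r=\big\{z:\ |\arg(z/\varepsilon)|<(30+5r)^\circ,\quad |\arg(z+\tfrac1{10})|<(75+5r)^\circ\big\}.$$
This convex set stays away from the cuts $\pm i[1,\infty)$ of $y=\operatorname{arcsinh}z$. Indeed, its points with $\operatorname{Re}z\le0$ have $|\operatorname{Re}z|<0.1$ and $|\operatorname{Im}z|<0.57$. Its image lies within distance 2 of $\mathbb R^+$.

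To each $z\in\Omega_r$ we attach a contour from $0$ to $\infty$ in $\Omega_r$. If $|\arg z|\le70^\circ$, it is the ray through $z$. If $\pm\arg z>70^\circ$, it is the segment $[0,z]$ followed by the half-line of direction $\pm70^\circ$. All its tangent directions lie within $35^\circ$ of $\psi$. We define $K$ and $L$ on these contours. We also define $\tilde S(t)$ on them, by the formula for $H(\nu t)$ with $z$ in place of $y$.

The set $\Omega_r$ may contain points with $\operatorname{Re}y<0$, where $e^{-\kappa y}$ is large. We therefore let the radius of analyticity in $x$ depend on position; weights of this kind also appear in [11]. Let $m(z)$ be the distance from $z$ to the sector $|\arg z|\le85^\circ$. It is Lipschitz, and on $\Omega_1$ it vanishes outside a fixed bounded set.

**Lemma 5.1.** *There is an absolute constant $A_0$ such that, on the contour attached to $z$, we have $m\le m(z)$ and*
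$$d(\operatorname{Re}y+A_0m)\ge c\,|dy|\ \text{ before }z,\qquad d\operatorname{Re}y\ge c\,|dy|\ \text{ after }z.$$

*Proof.* The function $m$ is homogeneous of degree one and does not increase in the directions $\pm70^\circ$. This gives $m\le m(z)$.

On a ray from $0$ with $|\arg z|\le88^\circ$, the argument of $dy$ lies between $0$ and $\arg z$. Hence $d\operatorname{Re}y\ge\cos88^\circ|dy|$. On the other rays, $dm\ge\sin3^\circ|dz|\ge c|dy|$, and it suffices to take $A_0$ large.

On the half-line of direction $70^\circ$ we have $\arg dy=70^\circ-\frac12\arg(1+z^2)$. There $-10^\circ<\arg(1+z^2)<180^\circ$, so $|\arg dy|\le75^\circ$. The direction $-70^\circ$ is symmetric. ∎

Fix an absolute constant $b_1\ge1+A_0\sup_{\Omega_1}m$. Let $\tilde{\mathcal A}_r$ be the space of functions holomorphic in $\Omega_r$, with norm
$$\|f\|_r=\sum_ke^{(b_1+r)\kappa}\Big(|f_k(\infty)|+\sup_{\Omega_r}e^{-A_0\kappa m}(1+|y|)\,|f_k-f_k(\infty)|\Big).$$

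**Lemma 5.2.** *The scale $\tilde{\mathcal A}_r$ is admissible for $\tilde S(t)$, and $\Lambda=\Delta_x+D^2$ has order 2.*

*Proof.* The spaces are algebras because $b_1-A_0m>0$.

After conjugation by $e^{-A_0\kappa m}$, Lemma 5.1 bounds the kernels of $K$ and $L$ by $\kappa e^{-c\kappa l}$, where $l$ is the arc length between $y$ and $y'$. The conjugated kernel of $\tilde S(t)$ is at most $C|s|^{-1/2}e^{-c|z-z'|^2/|s|}$. Since $\kappa\ge\kappa_0$ and $|s|\le1$, these kernels preserve the weight $1+|y|$. On constants,
$$K1=1-e^{-\kappa y},\qquad L1=1,\qquad\tilde S(t)1=1-\operatorname{erfc}(z/2s^{1/2}),$$
and $e^{-A_0\kappa m}|e^{-\kappa y}|\le e^{-c\kappa|y|}$. So all three operators have order 0.

The bound on the kernel of $K$ also gives a factor $C\kappa|z|$ for $|z|\le1$. Together with $\coth y-1=O(z^{-2})$ at infinity, this shows that $(\coth y)K$ has order 1.

For $z\in\Omega_r$ and small $c$, the circle of radius $ch|z|$ about $z$ lies in $\Omega_{r+h}$. On this circle $A_0m\le A_0m(z)+h$. By Cauchy's estimate $D$ has order 1. Clearly so does $\nabla_x$, and Remark 3.2 applies. ∎

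Since $b$ is large, $\mathcal Qa\in\tilde{\mathcal A}_1$. Let $\tilde Z_n$ be the terms of Lemma 3.3 formed with $\tilde S$ and $\Lambda$, starting from $\tilde Z_0=\tilde S(t)\mathcal Qa$.

Choose $y_0$ so small that $0<|\varepsilon Y|<y_0$ implies $\sinh(\varepsilon Y)\in\Omega_0$, and also $\varepsilon Y\in\mathcal D_0$ when $|\psi|<\pi/4$. For fixed $t,x$ and $Y>0$, put $\varepsilon_0=\min(1,y_0/Y)$ and
$$f(\varepsilon)=(\mathcal RZ)(t,x,\varepsilon Y),\qquad f_n(\varepsilon)=(\mathcal R\tilde Z_n)(t,x,\varepsilon Y),\qquad0<|\varepsilon|<\varepsilon_0.$$

**Proposition 5.3.** *Let $T$ be small enough and $t\le T$. Then $f$ is bounded and holomorphic for $|\arg\varepsilon|<45^\circ$, each $f_n$ is holomorphic for $|\arg\varepsilon|<100^\circ$, and in the respective sectors*
$$|f_n|\le C2^{-n}\ \text{ if }n|\varepsilon|^2\le1,\qquad\Big|f-\sum_{n\le N}f_n\Big|\le C2^{-N}\ \text{ if }N|\varepsilon|^2\le1. \tag{5.1}$$

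*Proof.* The contour attached to a point does not depend on $\varepsilon$, which gives holomorphy. The bound on $f$ comes from §4, and the bound on $f_n$ from Lemma 3.3(i).

Let $V=\sum_{n\le N}\tilde Z_n$. By (1.6), $\Delta=\partial_z^2+\Lambda$. Therefore
$$V_t-\nu\Delta V-B(V,V)=F:=-\nu\Lambda\tilde Z_N-\sum_{i,j\le N,\ i+j\ge N}B(\tilde Z_i,\tilde Z_j).$$
In $\tilde{\mathcal A}_0$ we have $V=O(1)$ and $F=O(2^{-N})$.

Now let $|\psi|<45^\circ$. The sector $|\arg z-\psi|<25^\circ$ lies in $\Omega_0$, and $m=0$ on it. Cauchy's estimate in this sector shows that $\tilde{\mathcal A}_0$ embeds in $\mathcal A_1$, because $(1+|y|)^{-1}\in L^2$. The two definitions of $K,L,B$ agree there.

Each mode of $V$ is bounded and holomorphic in $\mathcal D_1$, vanishes at $y=0$ for $t>0$, and has initial value $(\mathcal Qa)_k$. Green's identity on $\Gamma_\vartheta$, with the kernel of $S$, gives
$$V=S(t)\mathcal Qa+\mathcal N(V,V)+\int_0^tS(t-t')F(t')\,dt'.$$
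The boundary terms at infinity vanish because $\operatorname{Re}\nu>0$. Those at $0$ vanish because the kernel is $O(|y'|)$, while $V=o(1)$ and $\partial_yV=o(1/|y'|)$. Lemma 3.3(ii) in the scale $\mathcal A_r$ yields $\|V-Z\|_0\le C2^{-N}$. ∎

## 6. Factorial bounds for the two-scale expansion

Now $0<\varepsilon\le1$ and $\psi=0$. Put
$$\Sigma_r=\{\operatorname{dist}(y,\mathbb R^+)<\beta_r\},\qquad\mathcal S_r=\{|\arg Y|<\beta_r\},\qquad m_0(y)=(|\operatorname{Im}y|-\operatorname{Re}y)_+.$$
The convex set $\mathcal D_r$ lies in $\Sigma_r\cap\mathcal S_r$. We have $m_0=0$ on $\mathcal D_r$ and $m_0<1/2$ on $\Sigma_r$. We use three kinds of holomorphic functions:

- *outer* functions $U(x,y)$, with $\|U\|_r=\sum_k\sup_{\Sigma_r}e^{(1+r-2m_0)\kappa}|U_k|$;
- *inner* functions $W(x,Y)$, with $\|W\|_r=\sum_k\sup_{\mathcal S_r}e^{(1+r)(\kappa+\operatorname{Re}Y)}|W_k|$;
- *remainders* $\rho(\varepsilon,x,y)$, with $\|\rho\|_r=\sum_ke^{(1+r)\kappa}\sup_{0<\varepsilon\le1}\sup_{\mathcal D_r}|\rho_k|$.

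Outer and inner functions are called *pure*. With $Y=y/\varepsilon$, a pure function is also a remainder, of no larger norm. Suppose that
$$f=\sum_{j<J}\varepsilon^j(U_j+W_j)+\varepsilon^J\rho_J\quad\text{for every }J\ge0.$$
We then put $N_J(f;r)=\|U_J\|_r+\|W_J\|_r+\|\rho_J\|_r$.

The map $B$ is built from $K$, $L$, bounded Fourier multipliers, and the bilinear maps
$$\Pi(f,g)=f\,\partial_{x_l}g\qquad\text{and}\qquad\Pi(f,g)=(Kf)\,\partial_yg.$$

**Lemma 6.1.** *Let $A$ be one of $K$, $L$, $H(\nu t)$, $e^{-\nu t\kappa^2}$. For pure $V,V'$ and $j\ge0$,*
$$N_j(AV;r)\le C^{j+1}j!\,h^{-j}\|V\|_{r+h}, \tag{6.1}$$
$$N_j(\Pi(V,V');r)\le C^{j+1}j!\,(hh')^{-j-1}\|V\|_{r+h}\|V'\|_{r+h'}. \tag{6.2}$$
*In (6.1), $h=0$ is allowed when $j=0$. On remainders, $A$ has order 0 and $\Pi$ obeys the bilinear bound in (3.3).*

*Proof.* The claim on remainders follows from the kernel bounds of §4, since for $\psi=0$ the bound (4.1) holds for all $y\ne y'$.

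The following operators have order 1: $\kappa$ on all functions, $\partial_y$ on outer functions, and $Y$ and $Y\partial_Y$ on inner functions. For the derivatives, use Cauchy's estimate with radii $ch$ and $ch|Y|$. Splitting $h$ into equal parts shows that a product of $j$ such operators has norm at most $C^jj!\,h^{-j}$.

*The operators $K$ and $L$.* They map outer functions boundedly to outer functions. Indeed, $\operatorname{Re}y+2m_0$ increases along rays from $0$ at rate at least $2^{-1/2}$, and $m_0$ does not increase to the right. For inner $W$, let $IW=\int_Y^\infty W$, so that $\|IW\|_r\le\|W\|_r$. Integration by parts gives
$$KW=\varepsilon\kappa\,[(IW)(0)e^{-\kappa y}-IW+KIW],\qquad LW=\varepsilon\kappa\,[IW-LIW]. \tag{6.3}$$
The term with $e^{-\kappa y}$ is outer. Iterating (6.3) proves (6.1).

*The operator $H$.* On inner functions $H(\nu t)$ acts as $H(t)$ in the variable $Y$, and this is bounded. For outer $U$, Duhamel's formula reads
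$$H(s)U=U-U(0)\operatorname{erfc}(y/2\sqrt s)+\int_0^sH(s')\partial_y^2U\,ds'.$$
Iterating it, we obtain
$$H(\nu t)U=\sum_{j<J}\varepsilon^{2j}\Big[\frac{t^j}{j!}\partial_y^{2j}U-\partial_y^{2j}U(0)\,E_j\Big]+\varepsilon^{2J}\int_0^t\frac{(t-t')^{J-1}}{(J-1)!}H(\nu t')\partial_y^{2J}U\,dt'.$$
Here $E_0=\operatorname{erfc}(Y/2\sqrt t)$ and $E_{j+1}=\int_0^tE_j\,dt'$, so $|E_j|\le Ce^{-2\operatorname{Re}Y}$. This proves (6.1) for even orders. The odd coefficients vanish, and
$$\rho_{2J+1}=\varepsilon\rho_{2J+2}=\varepsilon^{-1}(\rho_{2J}-U_{2J}-W_{2J}).$$
The geometric mean of these two expressions bounds the odd remainders. The multiplier $e^{-\nu t\kappa^2}$ is treated in the same way, using Taylor's formula.

*Products.* A product of pure functions of the same kind is again of that kind. For a mixed product,
$$UW=\sum_{j<J}\varepsilon^j\,\frac{\partial_y^jU(0)}{j!}\,Y^jW+\varepsilon^JY^JW\int_0^1\frac{(1-\sigma)^{J-1}}{(J-1)!}\,(\partial_y^JU)(\sigma y)\,d\sigma. \tag{6.4}$$
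This proves (6.2) for $f\partial_{x_l}g$. It also proves (6.2) for $(KV)\partial_yV'$ when $V$ is outer. For inner $V'$ we write this product as $(KV/y)\,Y\partial_YV'$, and note that $y^{-1}K$ has order 1 on outer functions.

Suppose that $V$ and $V'$ are both inner. We use the same factorization, with
$$KV/y=\kappa Y^{-1}\int_0^Ye^{-\varepsilon\kappa(Y-Y')}V(Y')\,dY'.$$
The $j$-th Taylor coefficient and remainder of this expression in $\varepsilon$ are at most $\kappa^{j+1}|Y|^j\sup|V|/j!$. Multiplication by $Y\partial_YV'$ gives (6.2).

Finally, let $V$ be inner and $V'$ outer. Expand $KV$ by (6.3), and apply (6.4) to the mixed products. At order $j$ there are $O(j+1)$ terms. In each of them, for some $l\le j$, the factors $\kappa^lY^{j-l}$ and bounded operators act on $V$, while $\partial_y^{j-l+1}/(j-l)!$ acts on $V'$. Again (6.2) follows. ∎

We combine the orders in a formal norm, in the spirit of [3]. For a small $\eta>0$, let $\mathcal G_r$ have the norm
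$$\|f\|_{\mathcal G_r}=N_0(f;r)+\sum_{J\ge1}\eta^J\sup_{0<h\le r}\frac{h^{2J}}{J!}N_J(f;r-h).$$

**Lemma 6.2.** *If $\eta$ is small, the scale $\mathcal G_r$ is admissible for $S(t)$, and $\mathcal R$ has order 0.*

*Proof.* Suppose that $\|V\|_{r-h}\le i!\,h^{-2i}$ for $0<h\le r$ (or $\|V\|_r\le1$ if $i=0$). Put $h_*=hj/(2i+j)$, with $h_*=0$ if $j=0$. We use $(1+j/2i)^{2i}\le e^j$ and $i!\,(i+j)^j\le e^j(i+j)!$. They give
$$j!\,h_*^{-j}\,\|V\|_{r-h+h_*}\le(2e^2)^j(i+j)!\,h^{-2i-j}. \tag{6.5}$$

Let $f,g$ have coefficients $V_i,V'_i$, each a sum of two pure functions, and remainders $\rho_i,\rho'_i$. Write $\|f\|_{\mathcal G_r}=\sum\eta^ia_i$ as in the definition.

The $J$-th coefficient of $Af$ is the sum over $i\le J$ of the $(J-i)$-th coefficients of $AV_i$. Its $J$-th remainder is $\sum_{i<J}\rho_{J-i}(AV_i)+A\rho_J$. By (6.1) and (6.5),
$$\frac{h^{2J}}{J!}N_J(Af;r-h)\le\sum_{i+j=J}C^{j+1}a_i.$$
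Hence $A$ has order 0 once $C\eta\le1/2$.

The coefficients of $\Pi(f,g)$ are formed in the same way, and its $J$-th remainder is
$$\sum_{i+i'<J}\rho_{J-i-i'}\big(\Pi(V_i,V'_{i'})\big)+\sum_{i<J}\Pi(V_i,\rho'_{J-i})+\Pi(\rho_J,g).$$
Now write $\|f\|_{\mathcal G_{r+h_1}}=\sum\eta^ia_i$ and $\|g\|_{\mathcal G_{r+h_2}}=\sum\eta^ia_i'$. Apply (6.2) at radius $r-h$, with increments $h_1+h_*$ and $h_2+h_*'$. Then apply (6.5) to each factor. Since $(i+j)!\,(i'+j)!\le j!\,(i+i'+j)!$, we obtain
$$\frac{h^{2J}}{J!}N_J(\Pi(f,g);r-h)\le\frac1{h_1h_2}\sum_{i+i'+j=J}C^{j+1}a_ia'_{i'}.$$
Summing with the weights $\eta^J$ proves (3.3). ∎

**Proof of Theorem 2.1.** The outer function $\mathcal Qa$ lies in $\mathcal G_1$. Apply Lemma 3.3 in this scale with $\Lambda=0$. The terms $Z_n$ are the same functions as in §4, so $\|u^\nu(t)\|_{\mathcal G_{1/2}}\le C$ for $t\le T$. Taking $h=1/2$ gives $N_J(u^\nu;0)\le C(4/\eta)^JJ!$, which is the assertion. ∎

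Taylor's formula and Cauchy's estimates for $U_j$ now give, with constants depending on $Y$,
$$|c_J|\le C^{J+1}J!,\qquad\Big|f(\varepsilon)-\sum_{m<J}c_m\varepsilon^m\Big|\le C^{J+1}J!\,\varepsilon^J\qquad(0<\varepsilon<\varepsilon_0). \tag{6.6}$$

## 7. Summation of the inner series

This section uses only Proposition 5.3 and (6.6). We need three classical facts, the first two from [2].

(a) Let $F(w)$ be bounded and holomorphic on $\{|\arg w|\le95^\circ,\ |w|\ge w_0\}$. Put $\phi(p)=\frac1{2\pi i}\int F(w)e^{pw}\,dw/w$, integrated along the boundary. Then $\phi$ is holomorphic in a fixed sector around $\mathbb R^+$, where $|\phi(p)|\le Ce^{w_0|p|}\sup|F|$. Moreover $F(w)=w\int_0^\infty e^{-pw}\phi\,dp$ for $w>w_0$.

(b) If (6.6) holds and $p_0$ is small, then $f(\varepsilon)=\varepsilon^{-1}\int_0^{p_0}e^{-p/\varepsilon}\varphi\,dp+O(e^{-c/\varepsilon})$ as $\varepsilon\to0^+$.

(c) A bounded function on $(0,p_0)$ whose Laplace transform is $O(e^{-cw})$ as $w\to+\infty$ vanishes almost everywhere near $0$. This follows from the Phragmén–Lindelöf and Paley–Wiener theorems.

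Apply (a) to $f_n(1/w)$, with radius $w_n=\sqrt n+2/\varepsilon_0$. We obtain functions $\varphi_n$ with
$$|\varphi_n(p)|\le C2^{-n}e^{w_n|p|},\qquad\text{hence}\qquad\sum_n|\varphi_n(p)|\le Ce^{C|p|^2}. \tag{7.1}$$

**Lemma 7.1.** *For small $p>0$, $\ \sum_n\varphi_n(p)=\varphi(p)$.*

*Proof.* Let $\varepsilon>0$ be small and $N=\lfloor(4\varepsilon)^{-2}\rfloor$. For $n\le N$ we have $w_n\le1/(2\varepsilon)$, so
$$f_n(\varepsilon)=\varepsilon^{-1}\int_0^{p_0}e^{-p/\varepsilon}\varphi_n\,dp+O(2^{-n}e^{-p_0/2\varepsilon}).$$
Also $\sum_{n>N}|\varphi_n|\le C2^{-N/2}$ on $(0,p_0)$. By (5.1), the conclusion of (b) therefore holds with $\sum\varphi_n$ in place of $\varphi$. Subtract the two formulas and use (c). ∎

Put $F(\zeta)=f(\zeta^{-1/2})$ and $F_n(\zeta)=f_n(\zeta^{-1/2})$. The function $F$ is bounded and holomorphic for $\operatorname{Re}\zeta>\varepsilon_0^{-2}$. By the Paley–Wiener theorem, in that half-plane
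$$F(\zeta)=\zeta\int_0^\infty e^{-q\zeta}\Psi(q)\,dq, \tag{7.2}$$
where $e^{-\sigma q}\Psi\in L^2$ for every $\sigma>\varepsilon_0^{-2}$. Define $\Psi_n$ from $F_n$ in the same way, for $\operatorname{Re}\zeta$ large. The next lemma is a variant of the Nevanlinna–Sokal argument [20].

**Lemma 7.2.** *$\Psi$ is holomorphic for $\operatorname{Re}q>0$, $|\operatorname{Im}q|<\log2$. For $0<q<\log2$ we have $\Psi=\sum_n\Psi_n$.*

*Proof.* Fix an integer $N>\varepsilon_0^{-2}$. On the line $\operatorname{Re}\zeta=N$, (5.1) gives
$$F=\sum_{n\le N}F_n+\sum_{n>N}F_n\mathbf 1_{|\operatorname{Im}\zeta|\ge n}+R,\qquad|R|\le C2^{-\max(N,|\operatorname{Im}\zeta|)}.$$
After division by $\zeta$ the series converges in $L^2$, so we may invert the Laplace transform term by term.

The contribution of $R$ is holomorphic for $|\operatorname{Im}q|<\log2$. For real $q$ it is $O(2^{-N}e^{Nq})$.

For $n>N$ and $q>0$, rotate the two vertical half-lines to the horizontal half-lines $N\pm in-\mathbb R^+$. This is allowed because $F_n$ is holomorphic and $O(2^{-n})$ for $|\zeta|\ge n$, $|\arg\zeta|<200^\circ$. The result is holomorphic for $\operatorname{Re}q>0$ and bounded by
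$$C2^{-n}e^{n|\operatorname{Im}q|}\,e^{N\operatorname{Re}q}/\operatorname{Re}q.$$

The terms with $n\le N$ give $\Psi_n$. The same rotation, made at $N\pm iN$, shows that they are holomorphic for $\operatorname{Re}q>0$. This proves the first claim. It also gives $|\Psi-\sum_{n\le N}\Psi_n|\le C_q2^{-N}e^{Nq}$ for $q>0$. Let $N\to\infty$. ∎

**Proof of Theorem 2.2.** Part (i) follows from Lemma 7.1 and (7.1). Next, we have the elementary identity
$$\frac1\nu\int_0^\infty e^{-q/\nu}\,\frac{e^{-p^2/4q}}{\sqrt{\pi q}}\,dq=\frac{e^{-p/\varepsilon}}\varepsilon. \tag{7.3}$$
By (7.3) and uniqueness of the Laplace transform, the integral operator in (1.4) maps $\varphi_n$ to $\Psi_n$. By (7.1), these relations can be summed over $n$ when $q$ is small. Thus $\Phi=\Psi$ for small $q>0$. Lemma 7.2 now gives (ii), and (7.2) with $\zeta=1/\nu$ gives (iii). ∎

## 8. Necessity of the two levels

We may assume $T\le1$. Consider the data of Theorem 2.3(i). For $\mu=0$ the solution is the shear layer $\lambda(1-E)e_1$, where $E=\operatorname{erfc}(Y/2\sqrt t)$.

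Fix $k=\kappa e_1$ with $\kappa\in\kappa_0\mathbb N$, and put $\alpha=\varepsilon\kappa$. Let $\theta$ be the first component of $2e^{3\kappa}\partial_\mu Z_k|_{\mu=0}$. Its initial value is $e^{-\alpha Y}$.

**Lemma 8.1.** *For fixed $t,Y>0$ there are entire functions $\gamma_n(\alpha)=\sum_m\gamma_{m,n}\alpha^m$, independent of $\kappa$ and $\lambda$, such that*
$$\theta=e^{-i\kappa\lambda t}\sum_{n\ge0}(i\kappa\lambda)^n\gamma_n(\alpha).$$
*The series converges locally uniformly for $(\alpha,\kappa\lambda)\in\mathbb C^2$. There is $c>0$, independent of $\alpha$ and $n$, such that*
$$\gamma_n(\alpha)\ge e^{-\alpha^2t}\,(c|\alpha|)^n/n!\qquad(\alpha<0,\ n\ge1). \tag{8.1}$$

*Proof.* The velocity corresponding to $\theta$ is $(\theta-v,-iv)$, where $v=K\theta$. The constant part of the shear contributes $-i\kappa\lambda\theta$ to the linearization of (3.1). The rest contributes $\lambda\mathcal Qg$, where
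$$g_1=i\kappa E(\theta-v)-iE_yv,\qquad g_d=\kappa Ev.$$
Since $v_y=\kappa(\theta-v)$, we have $ig_1+g_d=(\kappa-\partial_y)(Ev)+2E_yv$. Therefore
$$\mathcal Qg=i\kappa E\theta-iE_yv+2iL(E_yv).$$
In the variable $Y$, the linearized equation becomes
$$\theta_t=\theta_{YY}-\alpha^2\theta-i\kappa\lambda\theta+i\kappa\lambda\mathcal M\theta,\qquad\theta|_{Y=0}=0,$$
where
$$\mathcal M\theta=E\theta-E_Y\mathcal J\theta+2\alpha\int_Y^\infty e^{-\alpha(Y'-Y)}(E_Y\mathcal J\theta)(Y')\,dY',\qquad\mathcal J\theta=\int_0^Ye^{-\alpha(Y-Y')}\theta\,dY'.$$

For complex $|\alpha|\le R$, the operators $\mathcal M$ and $H(t)$ are bounded in the norm $\sup e^{-RY}|\theta|$, uniformly for $t\le1$. This follows from $Y|E_Y|\le Ce^{-Y^2/8}$. The Volterra iteration thus converges, and gives the stated series with $\gamma_n=e^{-\alpha^2t}\theta_n(t,Y)$, where
$$\theta_0=H(t)e^{-\alpha Y},\qquad\theta_{n+1}=\int_0^tH(t-t')\,(\mathcal M\theta_n)(t')\,dt'.$$

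Let $\alpha<0$. Since $E>0$ and $E_Y<0$, all three terms of $\mathcal M$ preserve positivity. Hence $\theta_n\ge0$, and $\theta_0\ge1-E$. Put $I_n(t')=\int_1^2\theta_n(t',Y')\,dY'$. Keeping only the part $2\le Y'\le3$ of the last term of $\mathcal M$, we find
$$\mathcal M\theta_n\ge c|\alpha|\,I_n(t')\,\mathbf 1_{[1,2]},\qquad t/2\le t'\le t. \tag{8.2}$$
Also $\int_1^2H(\tau)\mathbf 1_{[1,2]}\ge c$ for $0\le\tau\le1$. Thus $I_{n+1}(t')\ge c|\alpha|\int_{t/2}^{t'}I_n$, and by induction
$$I_n(t')\ge c\,\big(c|\alpha|(t'-t/2)\big)^n/n!.$$
Insert this and (8.2) in the formula for $\theta_{n+1}(t,Y)$, keeping only $2t/3\le t'\le3t/4$. This gives (8.1). ∎

**Proof of Theorem 2.3.** (i) Our estimates did not use the reality of $a$, and $Z_n$ is a polynomial in $a$. Hence the $c_m$ are holomorphic in $(\lambda,\mu,x_1)$ on the product of the unit bidisc and a strip, and (6.6) holds uniformly there. The functions $v_m=m^{-1}\log(|c_m|/m!)$ are therefore plurisubharmonic and uniformly bounded above.

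We use a dichotomy of the kind employed in [17]. By Hartogs' lemma and the Bedford–Taylor theorem on negligible sets [10], either $v_m\to-\infty$ locally uniformly, or the set $\{\limsup v_m=-\infty\}$ is pluripolar. A pluripolar set meets $\mathbb R^3$ in a null set. So it suffices to exclude the first alternative.

Assume that it holds. Then for every $\delta>0$ we have $|c_m|\le C_\delta\delta^mm!$ on compact sets. Differentiate in $\mu$, take the $k$-th Fourier coefficient, and apply Cauchy's estimate on $|\lambda|=1/2$. By Lemma 8.1,
$$|\gamma_{m,n}|\,\kappa^{m+n}\le C_\delta\,\delta^mm!\,2^ne^{4\kappa}\qquad\text{for all }\kappa\in\kappa_0\mathbb N.$$
Choose $\kappa=\kappa_0(m+n+1)$. This gives
$$|\gamma_{m,n}|\le C_\delta(A_1\delta)^mA_1^n/n!,$$
where $A_1$ depends only on $\kappa_0$. Given $\alpha$, take $\delta<1/(2A_1|\alpha|)$. Then $|\gamma_n(\alpha)|\le C_\alpha A_1^n/n!$ for all $n$. This contradicts (8.1) when $\alpha<-A_1/c$.

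(ii) For a shear flow the nonlinear term vanishes. The first component of $f$ is
$$\int_0^\infty\frac{G(Y')\,dY'}{1+(\varepsilon Y'-2)^2},\qquad G(Y')=(\pi t)^{-1/2}e^{-(Y^2+Y'^2)/4t}\sinh(YY'/2t).$$
Continue it analytically to the ray $\arg\varepsilon=80^\circ$. The pole $Y'=(2+i)/\varepsilon$ crosses the path of integration. The continuation is therefore a bounded integral plus a nonzero multiple of $\varepsilon^{-1}G((2+i)/\varepsilon)$. The argument of the pole lies strictly between $-90^\circ$ and $-45^\circ$, so this last term is unbounded as $\varepsilon\to0$.

If $\varphi$ were exponentially bounded, (1.5) and (7.3) would give $f(\varepsilon)=\varepsilon^{-1}\int_0^\infty e^{-p/\varepsilon}\varphi\,dp$ for small $\varepsilon>0$. This function is bounded near $0$ on the same ray, a contradiction. ∎

## 9. Appendix: proof of Lemma 3.3

Time integrals are taken pointwise. For each of our norms, the norm of an integral is at most the integral of the norms. Put
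$$[f]_n=(n+1)\sup_{0<t\le T,\ 0\le r<1}t^{-n}(1-r)^{2n}\|f(t)\|_r.$$
With $h=(1-r)/(2n+2)$ we have
$$h^{-1}\|f(t)\|_{r+h}\le2e\,[f]_n\,t^n(1-r)^{-2n-1}.$$
Integration of $t^n$ gains a factor $1/(n+1)$. Hence (3.3) gives
$$[\mathcal N(f,g)]_{i+j+1}\le C_1[f]_i[g]_j,\qquad\Big[\int_0^tS(t-t')\Lambda f\,dt'\Big]_{n+1}\le C_1(n+1)[f]_n,$$
with $C_1$ independent of $T$.

In the range of $n$ stated in (i), $[Z_n]_n$ is therefore majorized by the $n$-th Taylor coefficient of the solution of
$$X(\tau)=M_0+C_1\tau\,(X+X^2)$$
that is analytic at $\tau=0$. Thus $[Z_n]_n\le A_2^{n+1}$ for some $A_2$. It follows that $\|Z_n(t)\|_{1/2}\le A_2(4A_2t)^n$, which is (i) when $16A_2T\le1$.

Let $\Lambda=0$. Summing the recursion shows that $Z=Z_0+\mathcal N(Z,Z)$. Define
$$\|f\|_*=\inf\Big\{\sum_n(4T)^n[f_n]_n:\ f=\sum_nf_n\Big\}.$$
Then
$$\sup_t\|f\|_{1/2}\le\|f\|_*\le\sup_t\|f\|_1,\qquad\|\mathcal N(f,g)\|_*\le4C_1T\|f\|_*\|g\|_*,\qquad\|Z\|_*\le2A_2.$$
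With $F=V-Z_0-\mathcal N(V,V)$ we have
$$V-Z=F+\mathcal N(V-Z,V)+\mathcal N(Z,V-Z).$$
If $4C_1T(M_0+2A_2)\le1/2$, this gives $\|V-Z\|_*\le2\|F\|_*$, and (ii) follows. ∎
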